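\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\prt}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ol}{\overline}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\newcommand{\Step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Euler flows with arbitrary bounded vorticity]{The 2D Euler equations with arbitrary bounded vorticity on exterior domains}
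\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness for the 2D incompressible Euler equations, in the plane or outside finitely many smooth obstacles, for every bounded initial vorticity. No decay or symmetry is assumed, and the velocity may grow like $|x|\log|x|$. The solutions with a given initial velocity are parametrized by two free functions of time, a drift and a strain. We then determine exactly which rates of growth of the velocity the equations can preserve. All sublinear powers can be preserved, and so can $|x|/\log|x|$, but no rate strictly between $|x|/\log|x|$ and $|x|\log|x|$ can. We also find the exact range in which Serfati's condition at infinity can be imposed, and show that bounded solutions satisfying it grow at most linearly in time.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}\label{S:Intro}

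An ideal incompressible fluid filling a planar domain $\Omega$ has a velocity $u$ and a pressure $p$ that obey the Euler equations,
\begin{equation}\label{e:Euler}
\left\{\begin{array}{rl}
\prt_tu+u\cdot\nabla u+\nabla p=0,\quad \dv u=0&\text{in }\Omega,\\
u\cdot n=0&\text{on }\prt\Omega,\\
u(0)=u^0&\text{in }\Omega.
\end{array}\right.
\end{equation}
The vorticity $\omega=\curl u$ is carried by the flow, so its $L^\infty$ norm is conserved. In a bounded domain, Yudovich \cite{Y} showed that this bound suffices for global existence and uniqueness. We ask whether it suffices when $\Omega$ is the plane or an exterior domain. For the plane, the question goes back at least to \cite{BMP}.

The known results all carry a further hypothesis. Serfati \cite{Serfati} assumed that the velocity is bounded. Ambrose, Kelliher, Lopes Filho, and Nussenzveig Lopes \cite{AKLN} completed his argument and carried it over to the exterior of one obstacle, with the bound $\norm{u(t)}_{L^\infty}\le Ce^{Ct}$. In the plane, velocities of size $|x|^\alpha$ with $\alpha<1/2$ were treated for short time by Cozzi and Kelliher \cite{CK} and for all time by Cobb and Koch \cite{CobbKoch}. Elgindi and Jeong \cite{EJ} reached linear growth under $m$-fold rotational symmetry, $m\ge3$. For general bounded vorticity, even local well-posedness at growth $|x|^{1/2}$ or faster is recorded as open in \cite{ILN}.

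We remove the further hypothesis. To describe the result, identify $\R^2$ with $\CC$. A bounded vorticity always has a velocity of size $O(|x|\log|x|)$, and in the plane that velocity is determined up to a field $a+b\bar x$. We call $a$ a \emph{drift} and $b$ a \emph{strain}. Our first theorem says that this is also the only freedom in the evolution: the drift and the strain, measured on one fixed annulus, may be prescribed as functions of time, and each choice gives exactly one global solution. The key to uniqueness is to compare flow maps with respect to the finite measure $(1+|x|)^{-3}dx$. The function $\log|x|$ is exponentially integrable for this measure, so growth at infinity does no more harm than the local singularities of $\nabla u$ do in Yudovich's proof.

We next ask whether a bound $|u^0(x)|\le Ch(1+|x|)$ can be kept at later times. Here is the formal reason for the answer. Let $a_R$ and $b_R$ be the drift and strain measured at distance $R$. Up to terms localized at the two radii, the equations give
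\begin{equation}\label{e:Formal}
\frac{d}{dt}(a_{R'}-a_R)\approx\frac1\pi\int_{R<|y|<R'}\frac{\bar u^2}{\bar y^3}\,dy,\qquad
\frac{d}{dt}(b_{R'}-b_R)\approx\frac3\pi\int_{R<|y|<R'}\frac{\bar u^2}{\bar y^4}\,dy .
\end{equation}
Serfati's solutions are those whose drift at infinity does not change. This requirement makes sense when the first integral converges as $R'\to\infty$, which is the origin of the exponent $1/2$. For a solution merely to stay sublinear, it is the strain at infinity that must vanish. The second formula then produces a strain of size $t\int_R^\infty h^2r^{-3}\,dr$ at distance $R$, and this has to be $O(h(R)/R)$. We prove that both of these conditions on $h$ are necessary and sufficient. Although \eqref{e:Formal} is quadratic in $u$, the solutions are global, because the irrotational part of $u$ does not interact with itself in these integrals and the energy of the remaining part changes slowly at large scales.

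We state the results in Section~\ref{S:Results}. Existence is proved for general data in Section~\ref{S:Existence} and in sublinear classes in Section~\ref{S:Sublinear}, and uniqueness in Section~\ref{S:Uniqueness}. These sections use kernel estimates whose proofs are postponed to Section~\ref{S:Kernel}. Section~\ref{S:Examples} contains the examples that show our conditions to be necessary, and Section~\ref{S:Comparison} relates our results and methods to earlier ones.

\section{Statement of results}\label{S:Results}

Throughout, $\Omega=\R^2\setminus(\ol O_1\cup\dots\cup\ol O_N)$ with $N\ge0$, where the obstacles $O_i$ are bounded, simply connected domains with $C^\infty$ boundaries and disjoint closures. We write $\Gamma=\prt\Omega$, let $B_R(x)$ be the open disk of radius $R$ about $x$, and set $B_R=B_R(0)$. After a dilation, $\ol O_i\subset B_{1/2}$ for all $i$. We put $\jb x_R=R+|x|$ and $\jb x=\jb x_1$. A number is \emph{dyadic} if it equals $2^k$ for an integer $k\ge0$, and all sums over $r$ run over dyadic numbers.

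Vectors are treated as complex numbers. With $\prt=\frac12(\prt_1-i\prt_2)$ and $\dbar=\frac12(\prt_1+i\prt_2)$,
\[
2\prt v=\dv v+i\curl v,\qquad v\cdot\nabla=v\prt+\bar v\dbar,\qquad \nabla^\perp=2i\dbar .
\]
A field without divergence or curl is thus antiholomorphic, and the Biot-Savart kernel is $K(x)=i/(2\pi\bar x)$.

Fix a smooth, radial, radially nonincreasing function $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Then $\eta=-(2\pi|x|)^{-1}\prt_r\chi$ is a probability density supported in $1\le|x|\le2$. Let $\chi_R=\chi(\cdot/R)$ and $\eta_R=R^{-2}\eta(\cdot/R)$. The drift and strain of $u$ at scale $R$ are
\[
a_R(u)=\int\eta_R(x)\,u(x)\,dx,\qquad b_R(u)=\int\eta_R(x)\,\frac{u(x)}{\bar x}\,dx .
\]

\begin{definition}
The space $Y$ consists of the continuous vector fields $u$ on $\ol\Omega$ that are divergence-free, are tangent to $\Gamma$, have bounded vorticity, and satisfy $u(x)=o(|x|^2)$ at infinity. Its norm is $\norm u_Y=\norm{\curl u}_{L^\infty}+\norm u_{L^\infty(\Omega\cap B_2)}$.
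\end{definition}

Every function in $L^\infty(\Omega)$ is the vorticity of an element of $Y$ (see Proposition~\ref{P:BS}).

\begin{definition}\label{D:Sol}
A \emph{solution} on $[0,T]$ is a field $u\in C([0,T]\times\ol\Omega)$, with $u(t)$ bounded in $Y$, such that
\[
\frac d{dt}\int_\Omega u\cdot\varphi=\int_\Omega(u\otimes u):\nabla\varphi
\]
for every divergence-free $\varphi\in C_c^\infty(\Omega)$.
\end{definition}

Our first result describes all solutions.

\begin{theorem}\label{T:All}
Let $u^0\in Y$ and $T>0$, and let $a,b\colon[0,T]\to\CC$ be continuous, with $a(0)=a_1(u^0)$ and $b(0)=b_1(u^0)$. There is exactly one solution $u$ on $[0,T]$ with
\[
u(0)=u^0,\qquad a_1(u(t))=a(t),\qquad b_1(u(t))=b(t).
\]
Its vorticity is transported by a measure-preserving flow, its circulation about each obstacle is conserved, and, with $C=C(\Omega)$,
\begin{equation}\label{e:Growth}
|u(t,x)|\le C\big(\norm{u^0}_Y+|a(t)|+|b(t)|\big)\jb x\log(e\jb x).
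\end{equation}
If initial velocities that are bounded in $Y$ converge to $u^0$ locally uniformly on $\ol\Omega$, and the prescribed functions converge uniformly to $a$ and $b$, then the solutions converge to $u$ locally uniformly on $[0,T]\times\ol\Omega$.
\end{theorem}

The condition $o(|x|^2)$ cannot be relaxed to $O(|x|^2)$: in the plane, $c(t)\bar x^2$ solves \eqref{e:Euler} with $a_1=b_1=0$ for any function $c$.

\begin{definition}
A \emph{growth bound} is a nondecreasing function $h\colon[1,\infty)\to(0,\infty)$ for which $h(r)/r$ is monotone. The space $S_h$ consists of those $u\in Y$ with $|u(x)|\le Ch(\jb x)$ for some $C$. A \emph{solution in $S_h$} is a solution for which this bound is uniform on $[0,T]$.
\end{definition}

For $h\equiv1$ this is the Serfati space $S$ of \cite{AKLN}, with norm $\norm u_S=\norm u_{L^\infty}+\norm{\curl u}_{L^\infty}$.

\begin{theorem}\label{T:Growth}
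Let $h$ be a growth bound. Every $u^0\in S_h$ is the initial value of a solution in $S_h$, on some time interval, if and only if either $h(r)\ge cr\log(er)$ for some $c>0$, or
\begin{equation}\label{e:H}
\int_R^\infty\frac{h(r)^2}{r^3}\,dr\le C\,\frac{h(R)}R\quad\text{for all }R\ge1 .
\end{equation}
In the first case $S_h=Y$ and Theorem~\ref{T:All} applies. In the second case, for every $u^0\in S_h$, every $T>0$, and every continuous $a\colon[0,T]\to\CC$ with $a(0)=a_1(u^0)$, there is exactly one solution in $S_h$ with $u(0)=u^0$ and $a_1(u(t))=a(t)$.
\end{theorem}

\begin{remark}\label{R:H}
Write $\eps(r)=h(r)/r$. Condition \eqref{e:H} forces $\eps$ to decrease to zero, and for nonincreasing $\eps$ it is equivalent to $\sum_{r\ge R}\eps(r)^2\le C\eps(R)$. It holds whenever $\int_1^\infty hr^{-2}\,dr<\infty$, so for $h=r^\alpha$ with $0\le\alpha<1$. It also holds for $h=r/\log(er)$, and up to a constant this is the largest example. Indeed, if $I(R)$ is the left side of \eqref{e:H}, then $-RI'=\eps^2\ge cI^2$, so that $\frac12\eps(R)^2\log R\le I(\sqrt R)\le C/\log R$. In particular, there are initial velocities of linear growth from which no solution in the class of linear growth starts.
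\end{remark}

Finally we consider the condition that selects Serfati's solutions. Call a solution \emph{inertial} if
\[
\lim_{R\to\infty}a_R\big(u(t)-u(0)\big)=0\quad\text{for every }t .
\]

\begin{theorem}\label{T:Inertial}
Let $h$ be a growth bound with $h(r)/r$ nonincreasing. If
\begin{equation}\label{e:H2}
\int_1^\infty\frac{h(r)^2}{r^2}\,dr<\infty,
\end{equation}
then for every $u^0\in S_h$ and $T>0$ there is exactly one inertial solution in $S_h$ on $[0,T]$ with $u(0)=u^0$. If \eqref{e:H2} fails, then some $u^0\in S_h$ has no inertial solution in $S_h$ on any time interval. For $h\equiv1$ the inertial solution satisfies, with $C=C(\Omega)$,
\begin{equation}\label{e:Linear}
\norm{u(t)}_{L^\infty}\le C\norm{u^0}_S\big(1+t\norm{u^0}_S\big).
\end{equation}
\end{theorem}

Since $h$ is nondecreasing, \eqref{e:H2} gives $h(r)\le C\sqrt r$ and hence implies \eqref{e:H}. For $h\equiv1$ and $N\le1$, the inertial solution is the one constructed in \cite{AKLN} (see Section~\ref{S:Comparison}), so \eqref{e:Linear} improves the exponential bound obtained there.

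\section{Existence for arbitrary bounded vorticity}\label{S:Existence}

\subsection{Reduction to the full plane}

For $u\in Y$, let $\gamma_i$ be the counterclockwise circulation of $u$ along $\prt O_i$. The \emph{extended vorticity} $\xi$ of $u$ equals $\curl u$ in $\Omega$ and $\gamma_i/|O_i|$ in $O_i$. Thus $\norm\xi_{L^\infty}\le C\norm u_Y$. We extend $u$ itself by zero to the obstacles.

For $R>0$ and $\xi\in L^\infty(\R^2)$, define
\[
V_R\xi(x)=\int k_R(x,y)\xi(y)\,dy,\qquad
k_R(x,y)=\frac i{2\pi}\Big[\frac1{\bar x-\bar y}+(1-\chi_R(y))\Big(\frac1{\bar y}+\frac{\bar x}{\bar y^2}\Big)\Big].
\]
The integral converges because
\begin{equation}\label{e:kFar}
k_R(x,y)=\frac i{2\pi}\,\frac{\bar x^2}{\bar y^2(\bar x-\bar y)}\quad\text{for }|y|\ge2R .
\end{equation}

By a \emph{plane field} we mean a continuous divergence-free field $v=o(|x|^2)$ on $\R^2$ with bounded curl. Its flux through each $\prt O_i$ is zero, so there is a unique harmonic function $q$ in $\Omega$ that vanishes at infinity and has $\prt_nq=-v\cdot n$ on $\Gamma$. Let $\BB v$ equal $\nabla q$ on $\ol\Omega$ and $-v$ in the obstacles. When $N=0$, $\BB v=0$. The following facts are proved in Section~\ref{S:Kernel}.

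\begin{prop}\label{P:BS}
\textup{(a)} For $\xi\in L^\infty(\R^2)$, $V_R\xi$ is a plane field with curl $\xi$, and
\begin{equation}\label{e:VBound}
|V_R\xi(x)|\le C\norm\xi_{L^\infty}\jb x_R\log(e\jb x_R/R).
\end{equation}
Every plane field $v$ with curl $\xi$ satisfies
\begin{equation}\label{e:Rep}
v=a_R(v)+b_R(v)\bar x+V_R\xi
\end{equation}
and, whenever $0<|x-x'|\le\lambda$,
\begin{equation}\label{e:Modulus}
|v(x)-v(x')|\le C|x-x'|\Big(\frac1\lambda\norm v_{L^\infty(B_{2\lambda}(x))}+\norm\xi_{L^\infty}\log\frac{e\lambda}{|x-x'|}\Big).
\end{equation}

\textup{(b)} For such a field, $a_R(\BB v)=b_R(\BB v)=0$ for all $R\ge1$, and
\begin{gather}
\norm{\BB v}_{L^2(\R^2)}\le C\norm v_{L^2(B_1)},\label{e:BL2}\\
|\BB v(x)|+\frac{|\BB v(x)-\BB v(x')|}{|x-x'|\log(e+|x-x'|^{-1})}\le C\big(\norm v_{L^\infty(B_2)}+\norm\xi_{L^\infty}\big),\quad x\ne x'\in\ol\Omega.\label{e:BLL}
\end{gather}
If $\xi$ is constant on each obstacle, then $v+\BB v$ lies in $Y$ and has extended vorticity $\xi$.

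\textup{(c)} If $u\in Y$ has extended vorticity $\xi$, then $u=v+\BB v$ with $v=a_1(u)+b_1(u)\bar x+V_1\xi$.
\end{prop}

From now on, $\xi$ and $v$ denote the extended vorticity and the plane field associated with $u$ as in (c). For $R\ge1$, $u$ and $v$ have the same drift and strain, which we often write simply as $a_R$ and $b_R$. By \eqref{e:BLL}, $u-v$ is bounded.

A continuous time-dependent field $u$ that is bounded in $Y$ is locally log-Lipschitz on $\ol\Omega$, tangent to $\Gamma$, and $O(|x|\log|x|)$. By Osgood's criteria it therefore has a unique global flow $X(t,\cdot)$, consisting of measure-preserving homeomorphisms of $\Omega$. We extend $X$ by the identity off $\Omega$.

\begin{lemma}\label{L:Transport}
For such a field the following are equivalent: \textup{(i)} $u$ is a solution; \textup{(ii)} $\xi(t,X(t,\cdot))=\xi(0)$ a.e., for every $t$; \textup{(iii)} $\prt_t\xi+\dv(u\xi)=0$ in the sense of distributions on $(0,T)\times\R^2$.
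\end{lemma}

\begin{proof}
The test fields in Definition~\ref{D:Sol} are the fields $\nabla^\perp\phi$ with $\phi\in C_c^\infty(\R^2)$ constant near each $\ol O_i$. For these, integration by parts gives
\[
\int u\cdot\nabla^\perp\phi=-\int\xi\phi,\qquad\int(u\otimes u):\nabla\nabla^\perp\phi=-\int\xi u\cdot\nabla\phi .
\]
So (i) is (iii) restricted to such $\phi$, and (ii) $\Rightarrow$ (iii) $\Rightarrow$ (i).

Assume (i), and let $\omega_\delta$ be a spatial mollification of $\omega$. Since $u(t)$ is bounded in $W^{1,2}_{loc}(\Omega)$, the commutator lemma \cite[Lemma II.1]{DL} gives $\prt_t\omega_\delta+u\cdot\nabla\omega_\delta\to0$ in $L^1_{loc}([0,T]\times\Omega)$. Trajectories that start in a compact subset of $\Omega$ stay in a compact subset. Integrating along them gives (ii) in $\Omega$. Then $\omega1_\Omega$ satisfies (iii) by itself, and subtracting this from (i) shows that each $\gamma_i$ is constant.
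\end{proof}

\subsection{Identities for the drift and the strain}

A plane field satisfies $\xi v=-i\prt(v^2)$. Hence, for a solution and for $\phi\in C_c^\infty(\R^2;\CC)$,
\begin{equation}\label{e:Weak}
\frac d{dt}\int\xi\phi=i\int\big(v^2\prt^2\phi-\bar v^2\dbar^2\phi\big)+\int\xi\,\BB v\cdot\nabla\phi .
\end{equation}
If $\phi$ is supported in $\Omega$, the same computation gives \eqref{e:Weak} with $u$ in place of $v$ and without the last term. If $\xi$ has compact support and $v$ is bounded, \eqref{e:Weak} extends to all smooth $\phi$ with $\nabla^l\phi=O(|y|^{-1-l})$ for $l\le2$.

Write $c^1_R=a_R$ and $c^2_R=b_R$. Comparing \eqref{e:Rep} at two scales $1\le R<R'$ gives
\begin{equation}\label{e:Diff}
c^j_{R'}-c^j_R=\frac i{2\pi}\int(\chi_{R'}-\chi_R)\,\bar y^{-j}\,\xi\,dy,\qquad j=1,2 .
\end{equation}
The test function here is supported in $\Omega$, so we obtain the precise form of \eqref{e:Formal}:
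\begin{equation}\label{e:Evol}
\frac d{dt}(c^j_{R'}-c^j_R)=\frac{j(j+1)}{2\pi}\int(\chi_{R'}-\chi_R)\,\bar u^2\,\bar y^{-j-2}\,dy+E^j_{R'}-E^j_R .
\end{equation}
The term $E^j_R$ collects the derivatives of $\chi_R$. It has the form $\int(\sigma_1u^2+\sigma_2\bar u^2)$, where $\sigma_1,\sigma_2$ are independent of $u$, supported in $R\le|y|\le2R$, and bounded by $CR^{-j-2}$.

For dyadic $R$ and $R'$ we have $\chi_{R'}-\chi_R=\sum_{R\le r<R'}\zeta_r$, where $\zeta_r=\chi_{2r}-\chi_r\ge0$ is radial and supported in $r\le|y|<4r$. If $g$ is antiholomorphic in $B_{4r}$, then $\bar g^2$ is a power series in $y$, and integration over circles yields the cancellation
\begin{equation}\label{e:Cancel}
\int\zeta_r\,\bar g^2\,\bar y^{-j-2}\,dy=0 .
\end{equation}

\subsection{Proof of existence}\label{S:ProofExistence}

\begin{proof}[Proof of existence in Theorem~\ref{T:All}]
Let $\xi^0$ be the extended vorticity of $u^0$.

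\Step{Step 1. Approximate solutions.}
Divide $[0,T]$ into $n$ equal intervals $[t_l,t_{l+1}]$ and start from $\xi_n(0)=\xi^0$. Given $\xi_n(t_l)$, transport it over $[t_l,t_{l+1}]$ by the steady field
\[
u_n=v_n+\BB v_n,\qquad v_n=a(t_l)+b(t_l)\bar x+V_1\xi_n(t_l).
\]
Then $\norm{\xi_n(t)}_{L^\infty}=\norm{\xi^0}_{L^\infty}$, $\xi_n=\xi^0$ in the obstacles, and $\prt_t\xi_n+\dv(u_n\xi_n)=0$.

\Step{Step 2. Compactness.}
By Proposition~\ref{P:BS}, the $u_n$ are locally bounded and locally equicontinuous in $x\in\ol\Omega$, uniformly in $n$ and $t$. The transport equation then makes the $\xi_n$ equicontinuous in time for the weak-$*$ topology. Along a subsequence, $\xi_n(t)\to\xi(t)$ weak-$*$, uniformly in $t$. Since $k_1(x,\cdot)\in L^1$, it follows from this and \eqref{e:Modulus} that $v_n\to v:=a+b\bar x+V_1\xi$ locally uniformly. By \eqref{e:BL2} and equicontinuity, $u_n\to u:=v+\BB v$ locally uniformly on $[0,T]\times\ol\Omega$. The same reasoning shows that $u$ is continuous in time.

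\Step{Step 3. The limit is a solution.}
These convergences give $\prt_t\xi+\dv(u\xi)=0$. By Proposition~\ref{P:BS}, $u$ has extended vorticity $\xi$, has the required initial value, drift, and strain, and satisfies \eqref{e:Growth}. Lemma~\ref{L:Transport} gives the rest.
\end{proof}

\begin{remark}\label{R:Compact}
If $\xi^0$ has compact support, the same construction works with the law $v=K*\xi+c$, where either $c=a(t)-a_1(K*\xi)$ or $c=0$. The norms of $\xi_n$ in $L^1$ and $L^\infty$ are conserved, so the velocities are uniformly bounded and the supports stay in a fixed disk. For the resulting solution, $v\in C([0,T];L^\infty)$, and $a_R=c$ and $b_R=0$ for all large $R$.
\end{remark}

\section{Existence with sublinear growth}\label{S:Sublinear}

\subsection{A local energy estimate}

We measure the energy of $v$ on a disk modulo irrotational fields. This keeps the pressure out of the estimate.

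\begin{lemma}\label{L:Energy}
Let $u$ be a solution, let $U=B_{3R}(x_0)$, and let $\psi(t)\in H^1_0(U)$ solve $\Delta\psi=\chi_R(\cdot-x_0)\xi(t)$. Then $v-\nabla^\perp\psi$ is antiholomorphic in $B_R(x_0)$, $\norm{\nabla\psi}_{L^2}\le C\norm v_{L^2(U)}$, and
\[
\Big|\frac d{dt}\norm{\nabla\psi}_{L^2}^2\Big|\le C\norm v_{L^2(U)}\Big(\frac1R\norm v_{L^\infty(U)}\norm v_{L^2(U)}+\norm\xi_{L^\infty}\norm{\BB v}_{L^2}\Big),
\]
where $C$ depends only on $\chi$.
\end{lemma}

\begin{proof}
Write $\chi$ for $\chi_R(\cdot-x_0)$ and $\norm\cdot$ for the norm of $L^2(U)$. The first assertion is clear. The second follows from $\norm{\nabla\psi}^2=\int v\cdot\nabla^\perp(\chi\psi)$ and Poincar\'e's inequality. By Lemma~\ref{L:Transport}, $\psi$ is Lipschitz in time with values in $H^1_0(U)$, and
\[
\frac12\frac d{dt}\norm{\nabla\psi}^2=-\int\xi\,\BB v\cdot\nabla(\chi\psi)-\int\xi v\cdot\nabla(\chi\psi).
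\]
The first integral is at most $C\norm\xi_{L^\infty}\norm{\BB v}\norm v$ in absolute value.

For the second, write $v=\nabla^\perp\Phi$ with $\Phi$ of mean zero on $U$, so that $\norm\Phi\le CR\norm v$. The function $z=\chi\Phi-\psi\in H^1_0(U)$ has $\Delta z=2\nabla\chi\cdot\nabla\Phi+\Phi\Delta\chi$. Hence
\[
\norm{\nabla^2(\chi z)}=\norm{\Delta(\chi z)}\le C\norm{\Delta z}\le CR^{-1}\norm v .
\]
Since $v\cdot\nabla\Phi=0$, we have $v\cdot\nabla(\chi\psi)=v\cdot F$, where $F=\Phi\nabla(\chi^2)-\nabla(\chi z)$ has compact support in $U$ and $\norm{\nabla F}\le CR^{-1}\norm v$. The identity $\xi v=-i\prt(v^2)$ now gives
\[
\Big|\int\xi v\cdot F\Big|\le C\int|v|^2|\nabla F|\le CR^{-1}\norm v_{L^\infty(U)}\norm v^2.\qedhere
\]
\end{proof}

\subsection{Proof of existence in $S_h$}\label{S:ProofSublinear}

\begin{proof}[Proof of existence in Theorems~\ref{T:Growth} and~\ref{T:Inertial}]
When $h\ge cr\log(er)$, existence follows from Theorem~\ref{T:All}. We treat the other two cases together. In Case~I, \eqref{e:H} holds and $a$ is given. In Case~II, \eqref{e:H2} holds and we seek an inertial solution. Recall that $\eps(r)=h(r)/r$ decreases to zero. We often use $h(Lr)\le Lh(r)$ for $L\ge1$, and $h\ge h(1)>0$.

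\Step{Step 1. Approximate solutions.}
Write $v^0=\nabla^\perp\Phi$ with $\Phi(0)=0$, so that $|\Phi|\le C|x|h(\jb x)$. For $n\ge2$ let $v^0_n=\nabla^\perp(\chi_n\Phi)$. These fields have compact support and equal $v^0$ on $B_n$. Uniformly in $n$, their curls $\xi_n^0$ are bounded and $|v^0_n|\le Ch(\jb x)$. Also $v^0_n=K*\xi^0_n$. Let $u_n$ be a solution as in Remark~\ref{R:Compact} starting from $\xi^0_n$, with the first choice of $c$ in Case~I and the second in Case~II. We drop the index $n$ until Step~6.

Let $R_0$ be a large dyadic number, to be chosen. Until Step~6, constants may depend on $\Omega$, $h$, $u^0$, $a$, and $T$, but not on $n$ or $R_0$. Set
\[
M(t)=1+\sup_{s\le t}\,\sup_x\frac{|v(s,x)|}{h(\jb x_{R_0})},\qquad\Lambda(t)=1+\Big(\int_0^tM^2\,ds\Big)^{1/2}.
\]
Then $M$ is continuous and $M(0)\le C$. By \eqref{e:BL2} and \eqref{e:BLL},
\[
\norm{\BB v}_{L^2}\le CMh(R_0),\qquad|u|\le CMh(\jb x_{R_0}).
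\]
Let $\kappa=\eps(R_0)$ in Case~I and $\kappa=\eps(R_0)+\int_{R_0}^\infty h^2r^{-2}\,dr$ in Case~II, so that $\kappa\to0$ as $R_0\to\infty$. In Steps~2--4 we fix a time $t$ for which
\begin{equation}\label{e:Boot}
(1+\sqrt T)\,\kappa M(t)^3\le1 .
\end{equation}
We write $\Lambda=\Lambda(t)$ and $[f]=f(t)-f(0)$. Note that $\kappa\Lambda\le1$.

\Step{Step 2. The velocity modulo drift and strain.}
Let $R\ge R_0$ be dyadic, let $|x|\le R$, and put $\lambda=\Lambda h(R)\le R$. By \eqref{e:Rep},
\[
v(x)-a_R-b_R\bar x=(\chi_\lambda K)*\xi(x)+\int\phi\,\xi,\qquad\phi(y)=k_R(x,y)-(\chi_\lambda K)(x-y).
\]
The convolution is bounded by $C\lambda$. The function $\phi$ is smooth, and for $l\le2$,
\[
|\nabla^l\phi(y)|\le C(\lambda+|x-y|)^{-1-l}\ \text{ if }|y|\le4R,\qquad
|\nabla^l\phi(y)|\le CR^2|y|^{-3-l}\ \text{ if }|y|\ge4R .
\]
We have $|v|\le CMh(R)$ in the first region and $|v(y)|\le CM\eps(R)|y|$ in the second. Also $\norm{\nabla\phi}_{L^2}\le C/\lambda$. So \eqref{e:Weak} gives $|\frac d{ds}\int\phi\,\xi|\le CM(s)^2h(R)^2/\lambda$, and therefore
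\begin{equation}\label{e:Step2}
\big|[v(x)-a_R-b_R\bar x]\big|\le C\lambda+C\Lambda^2h(R)^2/\lambda\le C\Lambda h(R).
\end{equation}

\Step{Step 3. The drift.}
We claim that
\begin{equation}\label{e:Step3}
|[a_R]|\le C\Lambda h(R)\quad\text{for dyadic }R\ge R_0 .
\end{equation}
In Case~II, let $R'\to\infty$ in \eqref{e:Evol} to get $|[a_R]|\le C\Lambda^2\int_R^\infty h^2r^{-2}\,dr\le C\Lambda$.

In Case~I, \eqref{e:Rep} at scale $1$ gives $|v(s,0)|\le C$. So \eqref{e:Step2} at $x=0$ proves the claim for $R=R_0$. For larger $R$, \eqref{e:Evol} gives
\[
|[a_R-a_{R_0}]|\le C\Lambda^2\int_{R_0}^{2R}\frac{h^2}{r^2}\,dr
\le C\Lambda^2\int_0^\infty\frac{\min\{\kappa r,h(2R)\}^2}{r^2}\,dr\le C\Lambda^2\kappa h(R),
\]
and the claim follows.

\Step{Step 4. The strain.}
Let $r\ge R_0$ be dyadic, and apply Lemma~\ref{L:Energy} with center $0$ and $R=4r$. For $s\le t$, by \eqref{e:Boot},
\[
\norm{\nabla\psi(s)}_{L^2}^2\le Cr^2h(r)^2\big(1+\eps(r)M(t)^3\big)\le Cr^2h(r)^2 .
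\]
Since $1/r\le C\kappa$, we also have $\norm{\BB v}_{L^2}\le Crh(r)$. Thus on $B_{4r}$ we can write $u=g+w$, where $g=v-\nabla^\perp\psi$ is antiholomorphic and $\norm w_{L^2(B_{4r})}\le Crh(r)$. As $u^2=g^2+w(2u-w)$, the cancellation \eqref{e:Cancel} yields
\[
\Big|\int\zeta_r\,\bar u^2\,\bar y^{-4}\,dy\Big|\le CM(s)\,\eps(r)^2 .
\]
The point is that this bound is linear in $M$. Moreover $|E^2_R|\le CM^2\eps(R)^2\le C\eps(R)$. Letting $R'\to\infty$ in \eqref{e:Evol} and summing by means of \eqref{e:H}, we find
\begin{equation}\label{e:Step4}
|[b_R]|\le C\eps(R)\int_0^tM\,ds\le C\Lambda\eps(R)\quad\text{for dyadic }R\ge R_0 .
\end{equation}

\Step{Step 5. A uniform bound.}
Given $x$, choose a dyadic $R$ with $\jb x_{R_0}\le R<2\jb x_{R_0}$. Combining \eqref{e:Step2}, \eqref{e:Step3}, and \eqref{e:Step4} shows that $M(t)\le C\Lambda(t)$, and so
\[
M(t)^2\le C+C\int_0^tM^2\,ds,
\]
for as long as \eqref{e:Boot} holds. By Gronwall's lemma, $M(t)\le M_*$ for such $t$, where $M_*\ge M(0)$ does not depend on $n$ or $R_0$. Now choose $R_0$ so large that $(1+\sqrt T)\kappa(2M_*)^3\le1$. By continuity, \eqref{e:Boot} holds on all of $[0,T]$.

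\Step{Step 6. Passage to the limit.}
With $R_0$ fixed, we have $|u_n|\le Ch(\jb x)$ uniformly in $n$. By \eqref{e:Evol} with $R'\to\infty$, the functions $b_1(u_n(t))$ are uniformly Lipschitz, and in Case~II so are the $a_1(u_n(t))$. Pass to a subsequence along which drift and strain converge uniformly. Steps~2 and~3 of Section~\ref{S:ProofExistence} then give a further subsequence converging locally uniformly to a solution $u$ in $S_h$ with $u(0)=u^0$. In Case~I, $a_1(u(t))=a(t)$. In Case~II, the bound $|a_R(u_n(t)-u_n(0))|\le C\int_R^\infty h^2r^{-2}\,dr$, valid for all $R\ge1$, passes to the limit, so $u$ is inertial.
\end{proof}

\subsection{Bounded velocities}

\begin{proof}[Proof of \eqref{e:Linear}]
Rescaling time and velocity, we may assume that $\norm{u^0}_S=1$. It is enough to show that $\norm{v(T)}_{L^\infty}\le C(1+T)$ for the approximate solutions of Case~II, because \eqref{e:BLL} then gives the same bound for $u$. For these solutions $v=K*\xi$ and $\norm{v(0)}_{L^\infty}+\norm\xi_{L^\infty}\le C$. In this proof, constants depend only on $\Omega$.

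Fix $R\ge1$ and consider the continuous function
\[
Z(t)=1+\sup_{s\le t}\,\sup_{x_0}R^{-1}\norm{v(s)}_{L^2(B_R(x_0))}.
\]
Evaluating \eqref{e:Rep} at the origin and translating gives, for every $\lambda>0$,
\begin{equation}\label{e:Moll}
v=(\chi_\lambda K)*\xi+\eta_\lambda*v .
\end{equation}
Taking $\lambda=R^{1/2}$, we obtain $\norm v_{L^\infty}\le C\lambda+CRZ/\lambda\le CR^{1/2}Z$. Hence also $\norm{\BB v}_{L^2}\le CR^{1/2}Z$.

Put $\sigma=TR^{-1/2}$. Since $\eta_R*v=((1-\chi_R)K)*\xi$, identity \eqref{e:Weak} gives
\[
|\prt_t(\eta_R*v)(x)|\le C\int\frac{|v(y)|^2\,dy}{(R+|x-y|)^3}+\frac CR\norm{\BB v}_{L^2}\le CR^{-1/2}Z^2,
\]
so $|\eta_R*v|\le C(1+\sigma Z^2)$. Next let $\psi$ be given by Lemma~\ref{L:Energy} with center $x_0$ and with $3R$ in place of $R$. The lemma gives $R^{-2}\norm{\nabla\psi}_{L^2}^2\le C(1+\sigma Z^3)$. On $B_R(x_0)$ the antiholomorphic field $g=v-\nabla^\perp\psi$ equals $\eta_R*g$, so there $|g|\le|\eta_R*v|+CR^{-1}\norm{\nabla\psi}_{L^2}$. Altogether,
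\[
Z(0)^2\le C_1,\qquad Z(t)^2\le C_1\big(1+\sigma Z(t)^3+\sigma^2Z(t)^4\big)\quad\text{for }t\le T .
\]
By continuity there is $\sigma_0=\sigma_0(C_1)>0$ such that $Z^2\le2C_1$ on $[0,T]$ whenever $\sigma\le\sigma_0$. The choice $R=1+(T/\sigma_0)^2$ gives $\norm{v(T)}_{L^\infty}\le CR^{1/2}\le C(1+T)$.
\end{proof}

\section{Uniqueness and continuous dependence on initial data}\label{S:Uniqueness}

We compare particle positions by a truncated relative distance, and average with a weight whose mass does not depend on $R$:
\[
d_R(x,x')=\min\Big\{\frac1{20},\frac{|x-x'|}{\jb x_R+\jb{x'}_R}\Big\},\qquad\rho_R(x)=\frac R{\jb x_R^3}.
\]
When $d_R(x,x')<1/20$ we have $|x-x'|<\frac18\min\{\jb x_R,\jb{x'}_R\}$, so the weights at $x$ and $x'$ are comparable. For measure-preserving bijections $X_1,X_2$ of the plane, let
\[
Q_R=\int d_R(X_1,X_2)^2\big(\rho_R(X_1)+\rho_R(X_2)\big)\,dy .
\]
The next estimate is proved in Section~\ref{S:Kernel}.

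\begin{prop}\label{P:Stability}
Let $\xi^0\in L^\infty(\R^2)$ and $\xi_j=\xi^0\circ X_j^{-1}$. Then, with $C$ independent of $R$,
\[
\int|V_R(\xi_1-\xi_2)|^2\jb x_R^{-2}\rho_R\,dx\le C\norm{\xi^0}_{L^\infty}^2Q_R .
\]
\end{prop}

\begin{proof}[Proof of uniqueness in Theorems~\ref{T:All}, \ref{T:Growth}, and~\ref{T:Inertial}]
Let $u_1,u_2$ be solutions with the same initial velocity, and let $X_1,X_2$ be their flows. We treat two settings at once.
\begin{itemize}
\item[(A)] The solutions have the same $a_1$ and $b_1$ at all times. Here we use only $R=1$, and set $\theta_R=1$ and $\ell(x)=\log(e\jb x)$.
\item[(B)] Both are solutions in $S_h$, where \eqref{e:H} holds. Either they have the same $a_1$ at all times, or \eqref{e:H2} holds and both are inertial. Here we use all dyadic $R$, and set $\theta_R=\eps(R)$ and $\ell\equiv1$.
\end{itemize}
Constants may depend on $T$ and on the bounds for the two solutions, but not on $R$. Define
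\[
D_R^2=\int|u_1-u_2|^2\jb x_R^{-2}\rho_R\,dx,\qquad D=\sup_R\frac{D_R}{\theta_R},\qquad P=\sup_R\frac{Q_R}{\theta_R^2}.
\]

\Step{Step 1. Pointwise bounds.}
Let $d=d_R(X_1,X_2)$ and $f=d/\theta_R$. We claim that
\begin{equation}\label{e:U1}
|u_j(t,x)|\le C\theta_R\,\ell(x)\jb x_R,\qquad f\le C,
\end{equation}
and that, wherever $0<d<1/20$,
\begin{equation}\label{e:U2}
|u_2(X_1)-u_2(X_2)|\le C|X_1-X_2|\big(\ell(X_1)+\log(e+1/f)\big).
\end{equation}
In setting (A), \eqref{e:U1} follows from Proposition~\ref{P:BS}, and we put $\lambda=\jb{X_1}$. In setting (B), the first bound holds because $h(\jb x_R)\le\eps(R)\jb x_R$. Also $\jb{X_j(t,y)}$ is comparable to $\jb y$, so $|X_1-X_2|\le\lambda:=Ch(\jb{X_1}_R)$, which gives $f\le C$. In both settings, \eqref{e:Modulus} with this $\lambda$ gives \eqref{e:U2} for $v_2$. For $\BB v_2$ it follows from \eqref{e:BLL}, since $|X_1-X_2|\ge Rd\ge cf$. Note that \eqref{e:U1} makes $D$ and $P$ bounded.

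\Step{Step 2. The flows in terms of the velocities.}
For fixed $y$, $d$ is Lipschitz in $t$, and its derivative vanishes at almost every time at which $d\in\{0,1/20\}$. At other times,
\[
|\prt_td|\le C\frac{|u_1(X_1)-u_2(X_2)|}{\jb{X_1}_R}+Cd\,\ell(X_1).
\]
Also $|\prt_t\rho_R(X_j)|\le C\ell(X_j)\rho_R(X_j)$. Using \eqref{e:U2}, we obtain
\[
\prt_t\Big(f^2\sum_j\rho_R(X_j)\Big)\le C\sum_jf^2\big(\ell(X_j)+\log(e+1/f)\big)\rho_R(X_j)
+Cf\,\frac{|(u_1-u_2)(X_1)|}{\theta_R\jb{X_1}_R}\,\rho_R(X_1).
\]
For any $\delta\in(0,1)$, since $f\le C$,
\[
f^2\big(\ell+\log(e+1/f)\big)\le C\log(e/\delta)\big(f^2+\delta^2e^{\ell/2}\big).
\]
To see this, treat the logarithm according to whether $f\ge\delta$, and note that $\ell>8\log(e/\delta)$ implies $\ell\le Ce^{\ell/4}\le C\delta^2e^{\ell/2}$. In both settings $\int e^{\ell/2}\rho_R\le C$. We integrate in $y$ and $t$, use that the flows preserve measure, apply the Cauchy-Schwarz inequality to the last term, and take the supremum over $R$. The result is
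\begin{equation}\label{e:U3}
P(t)\le C\int_0^t\Big(\log(e/\delta)(P+\delta^2)+D^2\Big)\,ds .
\end{equation}

\Step{Step 3. The velocities in terms of the flows.}
The weight $\jb x_R^{-2}\rho_R$ is at most $R^{-4}$ everywhere and is comparable to $R^{-4}$ on $B_1$. So by \eqref{e:BL2}, $D_R$ is bounded by a constant times the same norm of $v_1-v_2$. Now \eqref{e:Rep}, Lemma~\ref{L:Transport}, and Proposition~\ref{P:Stability} give
\[
D_R\le C\big(Q_R^{1/2}+R^{-1}|a_R(u_1-u_2)|+|b_R(u_1-u_2)|\big).
\]
In setting (A) the last two terms vanish. In setting (B), for every dyadic $r$,
\[
\int_{r\le|y|\le2r}|(u_1)^2-(u_2)^2|\,dy\le Ch(r)r^3D_r\le Cr^2h(r)^2D .
\]
Subtract the identities \eqref{e:Evol} for the two solutions. Since $b_{R'}(u_j)\to0$ as $R'\to\infty$,
\[
|b_R(u_1-u_2)|\le C\sum_{r\ge R}\eps(r)^2\int_0^tD\,ds\le C\eps(R)\int_0^tD\,ds .
\]
Likewise $|a_R(u_1-u_2)|\le C\sum h(r)^2r^{-1}\int_0^tD\,ds$. The sum is over $r\le R$ if the solutions have the same $a_1$, and over $r\ge R$ if they are inertial. The first sum is at most $C\sum_r\min\{r,h(R)\}^2r^{-1}\le Ch(R)$. The second is bounded by \eqref{e:H2}, and so is also at most $Ch(R)$. In every case, then,
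\begin{equation}\label{e:U4}
D(t)^2\le CP(t)+C\int_0^tD^2\,ds .
\end{equation}

\Step{Step 4. Conclusion.}
By \eqref{e:U3} and \eqref{e:U4}, the function $G=P+\int_0^tD^2\,ds$ satisfies
\[
G(t)\le C_*\log(e/\delta)\int_0^t(G+\delta^2)\,ds,
\]
with $C_*$ independent of $\delta$. Thus $G(t)\le\delta^2(e/\delta)^{C_*t}$. Letting $\delta\to0$ shows that $u_1=u_2$ for $t\le1/C_*$. The same $C_*$ serves from any starting time in $[0,T]$, so finitely many repetitions complete the proof.
\end{proof}

\begin{proof}[Proof of continuous dependence in Theorem~\ref{T:All}]
The extended vorticities are uniformly bounded, and the drifts and strains converge uniformly. By Steps~2 and~3 of Section~\ref{S:ProofExistence}, every subsequence of the solutions has a further subsequence converging locally uniformly to a solution with data $u^0$, $a$, $b$. By uniqueness, that limit is $u$.
\end{proof}

\section{Estimates for the Biot-Savart kernel}\label{S:Kernel}

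Both proofs in this section rest on the bound
\begin{equation}\label{e:kBound}
|k_R(x,y)|\le\frac{C\jb x_R^2}{\jb y_R^2\,|x-y|}.
\end{equation}
For $|y|\ge2R$ it follows from \eqref{e:kFar}. For $|y|\le2R$ it follows from $|k_R|\le C|x-y|^{-1}+CR^{-2}\jb x_R$ and $|x-y|\le2\jb x_R$.

\begin{proof}[Proof of Proposition~\ref{P:BS}]
(a) Integrating \eqref{e:kBound} in $y$ gives \eqref{e:VBound}. On $B_L$, the field $V_R\xi$ differs from $K*(\xi1_{B_{2L}})$ by an antiholomorphic function. So it is a plane field with curl $\xi$.

For $l=0,1$, the mean of $\bar x^{-l}(\bar x-\bar y)^{-1}$ over the circle $|x|=s$ is $-\bar y^{-l-1}$ if $s<|y|$, and $0$ if $s>|y|$. Since $\int_{|x|<|y|}\eta_R=1-\chi_R(y)$, both $a_R$ and $b_R$ annihilate $k_R(\cdot,y)$, and hence $V_R\xi$. If $v$ is any plane field with curl $\xi$, then $v-V_R\xi$ is antiholomorphic and $o(|x|^2)$. By Liouville's theorem it equals $a+b\bar x$. Applying $a_R$ and $b_R$ identifies $a$ and $b$, which proves \eqref{e:Rep}.

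For \eqref{e:Modulus}, write $v=K*(\xi1_{B_{2\lambda}(x)})+g$. The first term is bounded by $C\lambda\norm\xi_{L^\infty}$ and obeys the classical log-Lipschitz estimate, rescaled by $\lambda$. The second is antiholomorphic in $B_{2\lambda}(x)$, so Cauchy's estimate bounds its gradient on $B_\lambda(x)$.

(b) For $|x|>1/2$, $\nabla q$ is a series in $\bar x^{-m}$ with $m\ge2$, so its drift and strain vanish for $R\ge1$. Write $v=\nabla^\perp\Phi$ with $\Phi$ of mean zero on $B_1$, and let $z=\nabla^\perp(\chi_{1/2}\Phi)$. Then $z\cdot n=v\cdot n$ on $\Gamma$, so $\int_\Omega|\nabla q|^2=-\int_\Omega z\cdot\nabla q$. Since $\norm z_{L^2}\le C\norm v_{L^2(B_1)}$, this gives \eqref{e:BL2}.

Let $A=\norm v_{L^\infty(B_2)}+\norm\xi_{L^\infty}$. By \eqref{e:Modulus}, $\norm{v\cdot n}_{C^{1/2}(\Gamma)}\le CA$. Schauder's estimate for the Neumann problem shows that $\nabla q$ is continuous on $\ol\Omega$ and bounded by $CA$. Hence $v+\BB v\in Y$, and by Stokes' theorem its circulation about $O_i$ is $\int_{O_i}\xi$.

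It remains to prove the modulus of continuity in \eqref{e:BLL}. Away from $\Gamma$ it follows from interior estimates. Near $\Gamma$ we use a classical fact \cite[Section 2.3]{MP}: in a smooth bounded domain, a function $\psi\in H_0^1$ with bounded Laplacian has a log-Lipschitz gradient, with constant $C\norm{\Delta\psi}_{L^\infty}$. The stream function of $v+\BB v$ is constant on each $\prt O_i$, and can be taken to be $O(A)$ in $C^1(\ol\Omega\cap B_2)$. Subtract a combination of fixed bump functions taking those constant values, and multiply by $\chi$. The fact just quoted, applied in $\Omega\cap B_2$, shows that $v+\BB v$ is log-Lipschitz on $\ol\Omega\cap B_1$ with constant $CA$. By \eqref{e:Modulus}, the same is true of $v$.

(c) The field $u-v-\BB v$ is antiholomorphic in $\Omega$, tangent to $\Gamma$, and $o(|x|^2)$, and it has no circulation about any obstacle. In its Laurent series at infinity, the coefficients of $\bar x$ and $1$ are its strain and drift, which vanish. The coefficient of $1/\bar x$ vanishes because the total flux and circulation do. So the field is the gradient of a decaying harmonic function with zero Neumann data, and is zero.
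\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Stability}]
By scaling we may take $R=1$. We argue by duality. Let $g\in C_c^\infty(\R^2;\CC)$ with $\norm{\jb x^{5/2}g}_{L^2}=1$, and let $\Psi(y)=\int k_1(x,y)g(x)\,dx$. This function is smooth and $O(|y|^{-3})$, and
\begin{equation}\label{e:Dual}
\int g\,V_1(\xi_1-\xi_2)\,dx=\int\xi^0\big(\Psi(X_1)-\Psi(X_2)\big)\,dy .
\end{equation}
We first show that
\begin{equation}\label{e:Psi}
\norm{\jb y^{3/2}\Psi}_{L^2}+\norm{\jb y^{5/2}\nabla\Psi}_{L^2}\le C .
\end{equation}
By \eqref{e:kBound}, the map $\jb x^{5/2}g\mapsto\jb y^{3/2}\Psi$ has kernel at most $C\jb x^{-1/2}\jb y^{-1/2}|x-y|^{-1}$. Since $\int\jb y^{-3/2}|x-y|^{-1}\,dy\le C\jb x^{-1/2}$, Schur's test with the function $\jb x^{-1}$ shows that this map is bounded on $L^2$. That bounds the first term. Next,
\[
\prt\Psi=-\frac i2g-\frac i{2\pi}\,\prt\chi\,\Big(\frac1{\bar y}\int g+\frac1{\bar y^2}\int\bar xg\Big),
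\]
and $\int\jb x|g|\le C$, so $\norm{\jb y^{5/2}\prt\Psi}_{L^2}\le C$. Any compactly supported $\phi\in H^1$ satisfies $\norm{\nabla\phi}_{L^2}=2\norm{\prt\phi}_{L^2}$. Applying this to $\phi=\chi_L\jb y^{5/2}\Psi$ and letting $L\to\infty$ completes the proof of \eqref{e:Psi}.

Let $\mathcal M$ be the Hardy-Littlewood maximal operator, and $\mathcal M_s$ its restriction to radii at most $s$. We use the standard pointwise inequality (see \cite{Haj})
\[
|\Psi(y)-\Psi(y')|\le C|y-y'|\big(\mathcal M_s|\nabla\Psi|(y)+\mathcal M_s|\nabla\Psi|(y')\big),\qquad s=2|y-y'| .
\]
Set $F=|\Psi|+\jb y^{-3/2}\mathcal M(\jb\cdot^{5/2}|\nabla\Psi|)$. Then for all $y$ and $y'$,
\[
|\Psi(y)-\Psi(y')|\le Cd_1(y,y')\big(F(y)+F(y')\big).
\]
This is trivial if $d_1=1/20$. Otherwise $\jb\cdot$ is comparable to a constant on the disks of radius $s$ about $y$ and $y'$, and it follows from the previous inequality. By \eqref{e:Psi} and the maximal theorem, $\int F^2/\rho_1\le C$. Since the $X_j$ preserve measure, the Cauchy-Schwarz inequality bounds \eqref{e:Dual} by $C\norm{\xi^0}_{L^\infty}Q_1^{1/2}$.
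\end{proof}

\section{Examples of growth that is not preserved}\label{S:Examples}

Here we prove the negative assertions of Theorems~\ref{T:Growth} and~\ref{T:Inertial}. In each example $u$ is an arbitrary solution in $S_h$ with the stated initial velocity. Constants may depend on $u$ unless we say otherwise.

\subsection{Growth at most linear}

Suppose that $\eps(r)=h(r)/r$ is nonincreasing. Choose a real, nonzero $F\in C_c^\infty((1,4))$ and let
\begin{equation}\label{e:Data}
u^0=\nabla^\perp\sum_rr\,h(r)\,\Theta(x/r),\qquad\Theta(x)=(1+x+\bar x)F(|x|^2).
\end{equation}
The terms are supported in the disjoint annuli $r<|x|<2r$, so $u^0\in S_h$. It vanishes on $B_1$, and so coincides with its plane field. We have
\[
\ol{\nabla^\perp\Theta}=-2i\big((\bar x^2+\bar x)F'+F+|x|^2F'\big).
\]
Thus, on each circle about the origin, $\ol{u^0}$ is a polynomial of degree at most two in $\bar x$. The circular mean of $(\ol{\nabla^\perp\Theta})^2\bar x^{-j-2}$ is $-8(F')^2$ for $j=1$ and $-4(F')^2$ for $j=2$. It follows that for $j=1,2$, for dyadic $r$, and for $g$ antiholomorphic in $B_{4r}$,
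\begin{equation}\label{e:DataProps}
\int\zeta_r\,(\ol{u^0})^2\,\bar y^{-j-2}\,dy\le-c\,\frac{h(r)^2}{r^j},\qquad\int\zeta_r\,\ol{u^0}\,\bar g\,\bar y^{-j-2}\,dy=0 .
\end{equation}

\begin{lemma}\label{L:Lower}
Let $u$ be a solution in $S_h$ with initial velocity \eqref{e:Data}. There are $\tau>0$ and $R_1$ such that, for $j=1,2$ and all dyadic $R'>R\ge R_1$,
\[
\sum_{R\le r<R'}\frac{h(r)^2}{r^j}\le C\sum_{s\in\{R,R'\}}\Big(\big|c^j_s(u(\tau)-u^0)\big|+\frac{h(s)^2}{s^j}\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi\in H^1_0(B_{4r})$ solve $\Delta\phi=\xi(t)-\xi(0)=-\dv\int_0^tu\xi\,ds$. Then $\norm{\nabla\phi}_{L^2}\le Ctrh(r)$, and $g=v(t)-u^0-\nabla^\perp\phi$ is antiholomorphic in $B_{4r}$. So $u(t)=u^0+g+w$ there, with
\[
w=\nabla^\perp\phi+\BB v(t),\qquad\norm w_{L^2(B_{4r})}\le C(t+r^{-1})rh(r).
\]
Expand $u^2=(u^0)^2+2u^0g+g^2+w(2u-w)$. By \eqref{e:Cancel} and \eqref{e:DataProps},
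\[
\re\int\zeta_r\,\bar u^2\,\bar y^{-j-2}\,dy\le\big(-c+C(t+r^{-1})\big)\frac{h(r)^2}{r^j}.
\]
Choose $\tau$ and $R_1$ so that $C(\tau+R_1^{-1})\le c/2$, and integrate \eqref{e:Evol} over $[0,\tau]$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{T:Growth} when $h(r)/r$ is nonincreasing]
Take $j=2$ in Lemma~\ref{L:Lower}. Since $|b_s|\le C\eps(s)$, the right side is at most $C\eps(R)$. Letting $R'\to\infty$ gives $\sum_{r\ge R}\eps(r)^2\le C\eps(R)$ for all large dyadic $R$, and this implies \eqref{e:H}.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{T:Inertial}]
Suppose that \eqref{e:H2} fails. If \eqref{e:H} also fails, then \eqref{e:Data} has no solution in $S_h$ at all. So assume \eqref{e:H}, and let $\tilde h(r)=\min\{h(r),\sqrt r\}$. This growth bound satisfies \eqref{e:H}. It violates \eqref{e:H2}: either $\tilde h=h$ for large $r$, or $h(r)\ge\sqrt r$ for arbitrarily large $r$, and for each such $r$ the interval $[r,2r]$ contributes at least $1/2$ to the integral.

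Define $u^0$ by \eqref{e:Data} with $\tilde h$ in place of $h$, and let $u$ be a solution in $S_h$ starting from it. By Section~\ref{S:ProofSublinear} there is a solution in $S_{\tilde h}$ with the same initial value and the same $a_1$. By uniqueness in $S_h$, it equals $u$. We may therefore apply Lemma~\ref{L:Lower} with $\tilde h$ and $j=1$. As $R'\to\infty$ the left side diverges, while $\tilde h(R')^2/R'\le1$. Hence $|a_{R'}(u(\tau)-u^0)|\to\infty$, and $u$ is not inertial.
\end{proof}

\subsection{Growth at least linear}

In this range the mechanism is different. A strain that is present initially deforms the vorticity so as to increase the strain at all larger scales.

\begin{proof}[Proof of necessity in Theorem~\ref{T:Growth} when $h(r)/r$ is nondecreasing]
Let $m_k=2^{-k}h(2^k)$ and $\mu_k=\min_{0\le l\le k}(m_l+k-l)$. Then
\[
m_0\le\mu_k\le m_k,\qquad0\le\mu_{k+1}-\mu_k\le1 .
\]
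We exhibit $u^0\in S_h$ for which the existence of a solution in $S_h$ forces $\mu_k\ge ck$. This gives $h(r)\ge cr\log(er)$.

\Step{Step 1. The initial data.}
Let $\xi^0=0$ on $B_1$ and, with $\vartheta$ the polar angle,
\[
\xi^0=\frac1{\log2}\big(\sin4\vartheta-2(\mu_{k+1}-\mu_k)\sin2\vartheta\big)\quad\text{for }2^k\le|x|<2^{k+1}.
\]
Put $v^0=(L+\mu_0)\bar x+V_1\xi^0$ and $u^0=v^0+\BB v^0$, with $L>0$ to be chosen. By \eqref{e:Diff}, $b_{2^k}(u^0)$ is real and within $1$ of $L+\mu_k$. For any element of $Y$, \eqref{e:Diff} also gives
\begin{equation}\label{e:Crude}
|a_R-a_1|\le CR\norm\xi_{L^\infty},\qquad|b_{2R}-b_R|\le C\norm\xi_{L^\infty}.
\end{equation}
Using \eqref{e:Rep} at the dyadic scale $R$ with $R\le\jb x<2R$, we see that $u^0\in S_h$.

Let $u$ be a solution in $S_h$ starting from $u^0$. For $l\ge2$, the growth bound gives $|b_{2^{l-2}}|\le Cm_l$. With \eqref{e:Crude}, this yields $|b_{2^k}|\le C(m_l+k-l)$ for all $l\le k$. Hence
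\begin{equation}\label{e:bUpper}
|b_{2^k}(u(t))|\le C\mu_k .
\end{equation}

\Step{Step 2. An inequality for the strain.}
Let $R=2^k$ and $\phi=\zeta_R\bar y^{-2}$. By \eqref{e:VBound}, \eqref{e:Rep}, \eqref{e:BLL}, and \eqref{e:Crude}, there is $k_0$, depending on $u$, such that for $k\ge k_0$ we have $|u-b_R\bar y|\le CR$ on the support of $\phi$. Here $C$ depends only on $\chi$, because $\norm{\xi(t)}_{L^\infty}\le3/\log2$. So \eqref{e:Diff} and Lemma~\ref{L:Transport} give
\[
\Big|\frac d{dt}(b_{2R}-b_R)-\frac i{2\pi}\Big(b_R\int\xi\,\bar y\,\prt\phi+\bar b_R\int\xi\,y\,\dbar\phi\Big)\Big|\le C_0,
\]
with $C_0$ independent of $L$ and $u$. We take $L=C_0+2$.

With $s=|y|$,
\[
\bar y\,\prt\phi=\frac{\zeta_R'(s)}{2s},\qquad y\,\dbar\phi=e^{4i\vartheta}\Big(\frac{\zeta_R'(s)}{2s}-\frac{2\zeta_R(s)}{s^2}\Big),\qquad\int_0^\infty\zeta_R\,\frac{ds}s=\log2 .
\]
At $t=0$ the two integrals against $\xi$ therefore equal $0$ and $-2\pi i$. By Lemma~\ref{L:Transport} and \eqref{e:bUpper}, they change at a rate of at most $C\mu_k$. Thus $\beta_k(t)=\re b_{2^k}(u(t))$ satisfies, for $k\ge k_0$,
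\begin{equation}\label{e:beta}
\frac d{dt}(\beta_{k+1}-\beta_k)\ge\beta_k-C_0-C_1\mu_k^2t,\qquad\beta_k(0)\ge\mu_k+C_0+1 .
\end{equation}

\Step{Step 3. Summation over scales.}
By continuity there is $\tau>0$ with $\beta_{k_0}(t)\ge\beta_{k_0}(0)-1$ for $t\le\tau$. Fix $n>k_0$ and let $t_n=\min\{\tau,(2C_1\mu_n)^{-1}\}\ge c/\mu_n$. We claim that for $k_0\le k\le n$ and $t\le t_n$,
\[
\beta_k(t)-\beta_k(0)\ge-1+\frac t2\Sigma_k,\qquad\Sigma_k=\sum_{k_0\le l<k}\mu_l .
\]
This holds for $k=k_0$. If it holds for some $k<n$, then $\beta_k(t)\ge\mu_k+C_0$. So \eqref{e:beta} gives $\frac d{dt}(\beta_{k+1}-\beta_k)\ge\mu_k/2$, and the claim holds for $k+1$.

Taking $k=n$ and $t=t_n$, and using \eqref{e:bUpper}, we find $\Sigma_n\le C\mu_n^2$. Then also $\Sigma_{n+1}\le C\mu_n^2$, and
\[
\sqrt{\Sigma_{n+1}}-\sqrt{\Sigma_n}=\frac{\mu_n}{\sqrt{\Sigma_{n+1}}+\sqrt{\Sigma_n}}\ge c .
\]
Hence $\mu_n\ge c\sqrt{\Sigma_n}\ge c(n-k_0)$. Since $\mu_n\ge m_0>0$, the proof is complete.
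\end{proof}

\section{Comparison with other approaches}\label{S:Comparison}

In \cite{AKLN}, a solution is selected by requiring the Serfati identity. It is constructed as a locally uniform limit of solutions $u_n$ that decay at infinity and are bounded in $S$. For these, \eqref{e:Evol} gives $|a_R(u_n(t)-u_n(0))|\le C/R$ uniformly in $n$. The limit is therefore inertial, and is the solution of Theorem~\ref{T:Inertial}. The splitting of the kernel in Step~2 of Section~\ref{S:ProofSublinear}, and the choice of the splitting radius in terms of $\int_0^tM^2$, are Serfati's \cite{Serfati}, in the form given in \cite{AKLN}. The obstacle is handled in \cite{AKLN} by a conformal map. We treat it through the operator $\BB$, which is why the number of obstacles plays no role. Other treatments of bounded velocities in the plane, by Littlewood-Paley theory, are in \cite{Taniuchi,TTY}.

Kelliher \cite{Kelliher} showed that bounded solutions in the plane are parametrized by one vector-valued function of time, which a change of frame removes. Theorems~\ref{T:All} and~\ref{T:Growth} extend this picture. When $\Omega=\R^2$ and \eqref{e:H} holds, all solutions in $S_h$ with a given initial velocity are again related by a change of frame. Indeed, if $u$ is one of them and $G'=(\eta*u)(t,G)-a(t)$ with $G(0)=0$, then $u(t,x+G(t))-G'(t)$ is the one with drift $a$.

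Growing velocities were studied under integrability conditions on the vorticity in \cite{BMP,Brunelli}, and without them in \cite{Cozzi,CK,CobbKoch}. The notation $S_h$ and condition \eqref{e:H2} come from \cite{CK}, as does the use of the mollifier in \eqref{e:Moll}. For $h^2$ concave, that paper proves uniqueness and short-time existence in the plane under \eqref{e:H2}, and global existence for very slow growth. Theorem~\ref{T:Inertial} makes existence global in this whole range and shows that the range cannot be enlarged. Cobb and Koch \cite{CobbKoch} measure growth in the mean square rather than pointwise. Their data lie in $Y$, but we have not tried to propagate their norms. Chae and Wolf \cite{CW} obtain short-time solutions in a Campanato space that contains some fields of linear growth. This does not conflict with Theorem~\ref{T:Growth}, since their space consists of Lipschitz fields obeying a summability condition over scales.

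The solutions of Elgindi and Jeong \cite{EJ} are the case $\Omega=\R^2$, $a=b=0$ of Theorem~\ref{T:All} for $m$-fold symmetric data. Uniqueness preserves the symmetry. When $m\ge3$ the symmetry forces $a_R=b_R=0$ for all $R$, and \eqref{e:Rep} gives linear growth. They also observed that, without symmetry, different compactly supported approximations of one bounded vorticity can have different limits, so that some further datum is needed for uniqueness.

The use of local energy to obtain bounds for all time is due to Zelik \cite{Zelik}, and was developed by Gallay \cite{Gallay} and in \cite{CobbKoch}. In the plane, \eqref{e:Linear} is known from \cite{Zelik,Gallay}. Our proof follows the same scaling, with Lemma~\ref{L:Energy} replacing the estimates on the pressure. We do not know whether the linear rate is attained. In the uniqueness proof, the comparison of flows in mean square follows Loeper \cite{Loeper}, and the final limit $\delta\to0$ is a form of Yudovich's argument \cite{Y}.

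\begin{thebibliography}{99}

\bibitem{AKLN} D. M. Ambrose, J. P. Kelliher, M. C. Lopes Filho, and H. J. Nussenzveig Lopes, \emph{Serfati solutions to the 2D Euler equations on exterior domains}, J. Differential Equations 259 (2015); arXiv:1401.2655.

\bibitem{BMP} D. Benedetto, C. Marchioro, and M. Pulvirenti, \emph{On the Euler flow in $\R^2$}, Arch. Rational Mech. Anal. 123 (1993).

\bibitem{Brunelli} E. Brunelli, \emph{On the Euler equation in the plane}, Comm. Partial Differential Equations 35 (2010).

\bibitem{CW} D. Chae and J. Wolf, \emph{The Euler equations in a critical case of the generalized Campanato space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021).

\bibitem{CobbKoch} D. Cobb and H. Koch, \emph{Unbounded Yudovich solutions of the Euler equations}, arXiv:2410.05054.

\bibitem{Cozzi} E. Cozzi, \emph{Solutions to the 2D Euler equations with velocity unbounded at infinity}, J. Math. Anal. Appl. 423 (2015).

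\bibitem{CK} E. Cozzi and J. P. Kelliher, \emph{Well-posedness of the 2D Euler equations when velocity grows at infinity}, Discrete Contin. Dyn. Syst. 39 (2019); arXiv:1709.07422.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Symmetries and critical phenomena in fluids}, Comm. Pure Appl. Math. 73 (2020); arXiv:1610.09701.

\bibitem{Gallay} Th. Gallay, \emph{Infinite energy solutions of the two-dimensional Navier-Stokes equations}, Ann. Fac. Sci. Toulouse Math. (6) 26 (2017), 979--1027.

\bibitem{Haj} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem{ILN} G. Iyer, M. C. Lopes Filho, and H. J. Nussenzveig Lopes, \emph{Incompressible 2D Euler equations with non-decaying random initial vorticity}, arXiv:2512.07096.

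\bibitem{Kelliher} J. P. Kelliher, \emph{A characterization at infinity of bounded vorticity, bounded velocity solutions to the 2D Euler equations}, Indiana Univ. Math. J. 64 (2015); arXiv:1404.3404.

\bibitem{Loeper} G. Loeper, \emph{Uniqueness of the solution to the Vlasov-Poisson system with bounded density}, J. Math. Pures Appl. 86 (2006).

\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.

\bibitem{Serfati} Ph. Serfati, \emph{Solutions $C^\infty$ en temps, $n$-$\log$ Lipschitz born\'ees en espace et \'equation d'Euler}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995).

\bibitem{Taniuchi} Y. Taniuchi, \emph{Uniformly local $L^p$ estimate for 2-D vorticity equation and its application to Euler equations with initial vorticity in bmo}, Comm. Math. Phys. 248 (2004).

\bibitem{TTY} Y. Taniuchi, T. Tashiro, and T. Yoneda, \emph{On the two-dimensional Euler equations with spatially almost periodic initial data}, J. Math. Fluid Mech. 12 (2010).

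\bibitem{Y} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\bibitem{Zelik} S. Zelik, \emph{Infinite energy solutions for damped Navier-Stokes equations in $\R^2$}, J. Math. Fluid Mech. 15 (2013).

\end{thebibliography}

\end{document}
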